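\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\pc}{P_{\bf c}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\subset\!\subset}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Plateau's Laws for Immiscible Fluids}
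\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 49Q05}

\begin{document}

\begin{abstract}
Taylor's theorem states that the films of a soap bubble cluster in $\R^3$ meet only in threes along curves, and that these curves meet only in fours at points. We prove the same for any number of immiscible fluids whose surface tensions $\{c_{jk}\}$ are the edge lengths of a nondegenerate Euclidean simplex. This is an open set of weights, which contains the equal weights and every admissible choice for three fluids, and the conclusion can fail on its boundary. For these weights we also show that every entire minimizer in $\R^3$ is a cone dual to a simplex. It follows that a locally minimizing $(N,M)$-cluster in $\R^3$ satisfies lower volume density bounds, has bounded proper chambers, and has $M\leq 4$. The classification of cones involves no enumeration of cases.
\end{abstract}

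\maketitle

\section{Introduction}

An equilibrium of immiscible fluids is modeled by a partition of space which minimizes the weighted area $\sum_{j<k}c_{jk}\Hm^{2}(\pa^*\X(j)\cap\pa^*\X(k))$ under volume constraints \cite{Alm76,Whi96}. When the weights are equal this is the soap bubble problem, and Taylor \cite{Tay73,Tay76} proved that minimizers in $\R^3$ obey Plateau's laws. The corresponding structure in higher dimensions, away from a small set, is due to Simon \cite{Sim93} and Colombo-Edelen-Spolaor \cite{CES}. For entire Almgren minimizing sets in $\R^3$ we refer to the recent work of Caselli-Lihn \cite{CasLih}.

\medskip

Much less is known for unequal weights. Lawlor-Morgan \cite{LawMor94} showed that cones dual to simplices are minimizing, Leonardi \cite{Leo01} showed that a third fluid cannot infiltrate between two others, and Morgan \cite{Mor98} proved the regularity of planar clusters. Junctions with integer weights have been studied in the theory of currents modulo $p$ \cite{DHMSS}. White \cite{Whi86} announced partial regularity results for general weights, but to our knowledge the proofs have not appeared, and the list of possible singularities in $\R^3$ has not been determined. Taylor obtains her list by writing down the ten geodesic nets in $\mathbb S^2$ with $120^\circ$ angles and finding a competitor for each of seven of them. With arbitrary weights there are infinitely many combinatorial types of nets, each depending on continuous parameters.

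\medskip

This gap is felt in the theory of $(N,M)$-clusters, the partitions with $N$ chambers of finite volume and $M$ of infinite volume introduced by Alama-Bronsard-Vriend \cite{ABV}. Bronsard-Novack \cite{BroNov} proved that, under a symmetry condition on the weights, the lens is the only locally minimizing $(1,2)$-cluster in $\R^n$ for $n\le7$. For non-uniqueness in higher dimensions see \cite{BNNS,NPT25,NNS}. The argument of \cite{BroNov} starts from two facts: the finite chamber is bounded, and the blow-down is known. As observed in \cite[Remark 4.2]{BroNov}, for general weights and four or more chambers even lower volume density bounds are missing, and boundedness is unclear when $M>2$ and $N>1$. The bound $M\le 3$ in the plane was proved for equal weights by Novaga-Paolini-Tortorelli \cite{NPT}.

\medskip

In this paper we settle these questions in $\R^3$ for a natural class of weights. Our main results (Theorems \ref{thm:plateau} and \ref{thm:bernstein}) read as follows:

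\begin{center}
If the weights are the edge lengths of a nondegenerate Euclidean simplex, then minimizing interfaces in $\R^3$ are $C^{1,\alpha}$ surfaces meeting in threes along $C^{1,\alpha}$ curves, which meet in fours at isolated points. The only entire minimizers are the cones modeling this behavior.
\end{center}

\noindent For three fluids the hypothesis is just the strict triangle inequality. The regularity theorem allows lower order terms, so it applies in the presence of gravity, or of the nonlocal term in the triblock copolymer energy which motivated \cite{ABV,BroNov}.

\medskip

Section \ref{sec:results} contains the statements and an outline of the proof, and Section \ref{sec:prelim} collects preliminaries. Regularity near the model cones is established in Section \ref{sec:reg}. In Section \ref{sec:proof} we show that there are no other cones and prove the main results.

\section{Results}\label{sec:results}

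\subsection{Weighted partitions}
Throughout, $J\ge2$ is the number of fluids, and the weights ${\bf c}=\{c_{jk}\}$ satisfy
\begin{equation}\tag{Eucl.}\label{eq:eucl}
c_{jk}=|q_j-q_k|\qquad\text{for some affinely independent }q_1,\dots,q_J\in\R^{J-1}.
\end{equation}
A \emph{partition} $\X=\{\X(j)\}_{j=1}^J$ of an open set in $\R^n$ consists of sets of locally finite perimeter, possibly empty, which are disjoint and cover it up to null sets. We write $\X(j,k)=\pa^*\X(j)\cap\pa^*\X(k)$ and
\[
\pc(\X;A)=\sum_{j<k}c_{jk}\Hm^{n-1}(\X(j,k)\cap A).
\]
We denote by $\pa\X$ the support of this measure, and by $\X\Delta\X'$ the set where two partitions have different labels.

\begin{definition}[Minimizers]
$\X$ is a \emph{$\Lambda$-minimizer} in $U$ if
\[
\pc(\X;B)\le \pc(\X';B)+\Lambda|\X\Delta\X'|\qquad\text{whenever }\X\Delta\X'\cc B\cc U\text{ and $B$ is a ball.}
\]
If $\Lambda=0$ it is a \emph{minimizer}, and if also $U=\R^n$ it is an \emph{entire minimizer}.
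\end{definition}

\begin{definition}[Standard cones]\label{def:standard}
Let $I\subset\{1,\dots,J\}$, and let $\{p_i\}_{i\in I}\subset\R^n$ satisfy $|p_i-p_j|=c_{ij}$. The associated \emph{standard cone} is the partition
\[
\K(i)=\{x:\ p_i\cdot x>p_j\cdot x\ \text{ for all }j\in I\setminus\{i\}\},\qquad i\in I.
\]
\end{definition}

\noindent By \eqref{eq:eucl}, $|I|\le n+1$, and $I$ determines $\K$ up to an orthogonal map. In $\R^3$ the interface is empty if $|I|=1$ and a plane if $|I|=2$. It consists of three half-planes if $|I|=3$, and of six sectors meeting along four rays if $|I|=4$. We call these half-planes and sectors the \emph{faces} of $\K$, and the line or rays its \emph{edges}.

\begin{definition}[Plateau's laws]
A partition of $U\subset\R^3$ \emph{obeys Plateau's laws at $x$} if it has a unique tangent cone at $x$, this cone is standard with some label set $I$, and near $x$ the following hold.
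\begin{enumerate}[label=(\roman*)]
\item Only the fluids in $I$ are present.
\item Each three of them meet along one $C^{1,\alpha}$ arc, which passes through $x$ if $|I|=3$ and ends at $x$ if $|I|=4$.
\item Each two of them meet along one graph over the plane of the corresponding face. This graph is bounded by the arcs in (ii) and is $C^{1,\alpha}$ up to its boundary.
\end{enumerate}
\end{definition}

\subsection{Statements}

\begin{theorem}[Plateau's laws for immiscible fluids]\label{thm:plateau}
If $\bf c$ satisfies \eqref{eq:eucl}, then there is $\alpha({\bf c})>0$ such that every $\Lambda$-minimizer in an open set $U\subset\R^3$ obeys Plateau's laws at every point of $U$.
\end{theorem}

\begin{theorem}[Classification of entire minimizers]\label{thm:bernstein}
If $\bf c$ satisfies \eqref{eq:eucl}, then the entire minimizers in $\R^3$ are exactly the translates of the standard cones.
\end{theorem}

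Recall that a $\bf c$-locally minimizing $(N,M)$-cluster, with $N+M=J$, minimizes $\pc$ among compactly supported variations preserving the volumes of its $N$ proper chambers. The case $M=1$ includes the classical minimizing clusters of immiscible fluids.

\begin{corollary}[Structure of $(N,M)$-clusters]\label{cor:NM}
If $\bf c$ satisfies \eqref{eq:eucl} and $\X$ is a $\bf c$-locally minimizing $(N,M)$-cluster in $\R^3$, then $\X$ obeys Plateau's laws everywhere, and there are $\e,r_0>0$ such that
\begin{equation}\label{eq:density}
|\X(j)\cap B_r(y)|\ge\e r^3\qquad\text{if }y\in\pa\X(j),\ r<r_0,\ 1\le j\le J.
\end{equation}
Moreover, the proper chambers are bounded, $M\le4$, and every blow-down of $\X$ is a standard cone whose fluids are the improper chambers.
\end{corollary}

\begin{remark}[Sharpness]
Take four fluids with $c_{13}=c_{24}=s\in(0,2)$ and all other weights equal to $1$. Then \eqref{eq:eucl} holds exactly when $s<\sqrt2$. For $s\ge\sqrt2$, the four quadrants times $\R$ form an entire minimizer, calibrated in the sense of \cite{LawMor94} by the vertices of a unit square. Similarly, take five fluids with $c_{45}=s$ and all other weights $1$. Then \eqref{eq:eucl} holds exactly when $s<\sqrt{8/3}$, and for $\sqrt{8/3}\le s<2$ the cone dual to the triangular bipyramid is minimizing. In both families Plateau's laws fail as soon as \eqref{eq:eucl} does. We make no claim about the structure of minimizers for weights violating \eqref{eq:eucl}.
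\end{remark}

\begin{remark}[Higher dimensions]
By Theorem \ref{thm:bernstein} and Almgren's stratification, a $\Lambda$-minimizer in $\R^n$ has a standard tangent cone at every point outside a set of Hausdorff dimension at most $n-4$. Theorem \ref{thm:bernstein} is false in $\R^4$ even for equal weights, because of Brakke's cone over the hypercube \cite{Bra91}. There the piecewise linear cones have been classified \cite{Sul95,Val}, but the general classification remains open.
\end{remark}

\subsection{Discussion}
A stationary cone in $\R^3$ is dual to a convex polytope whose edge lengths are the weights; for equal weights this is the point of view of Sullivan \cite{Sul95}. Translating the faces of the cone creates new interfaces, dual to diagonals of the polytope. Some of these lower the energy and others raise it, and there seems to be no way to choose a good competitor explicitly.

We let minimization make the choice. Suppose that a non-standard minimizing cone exists, and take one of least density. In the spirit of Hardt-Simon \cite{HarSim}, we perturb its boundary values by translating the faces. The extended monotonicity formula of Gromov and Ekholm-White-Wienholtz \cite{EWW} shows that the singularity disappears, and a blow-up produces an entire minimizer with only standard singularities which is not a cone. We then test its stability with the vector-valued normal displacement $(q_k-q_j)/c_{jk}$. This is where \eqref{eq:eucl} is essential: the terms on the triple curves cancel, so the minimizer is piecewise flat. Such traces of the second variation were used for equal weights by Milman-Neeman \cite{MilNee}; see also the Bernstein theorem of Wang \cite{Wan}. A piecewise flat minimizer defines a folding of a solid polytope, and a folding can only shorten diagonals. Now every translation of the faces is favorable or neutral, which leads to a contradiction.

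This argument needs regularity near standard cones with real weights, where foreign fluids may a priori be present at all scales. We prove it by De Giorgi's method, with the excess defined by a paired calibration \cite{LawMor94,Bra91}. Boundary data near a triple line are regularized by a selection principle of the type introduced by Cicalese-Leonardi \cite{CicLeo}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
In this section $n\in\{2,3\}$. The unit normal to $\X(j,k)$ pointing into $\X(k)$ is $\nu_{jk}$. We say that $\X$ is \emph{$\delta$-close} to $\X'$ in $B_r(x)$ if $|(\X\Delta\X')\cap B_r(x)|\le\delta r^n$. Convergence of partitions is in $L^1_{\rm loc}$.

Since $\pc(\X;\cdot)$ is the total variation of $\sum_jq_j{\bf 1}_{\X(j)}$, the following facts are proved as for sets \cite[Chapters 21 and 28]{Mag12}, and we use them freely.
\begin{itemize}
\item A $\Lambda$-minimizer satisfies $\pc(\X;B_r(x))\le Cr^{n-1}+C\Lambda r^n$. Sequences of $\Lambda$-minimizers subconverge to $\Lambda$-minimizers, and their energy measures converge.
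\item The function $r^{1-n}\pc(\X;B_r(x))+C\Lambda r$ is increasing. Its limit at $r=0$ is the \emph{density} $\Theta(\X,x)$, which is upper semicontinuous in $(\X,x)$. For a minimizer this function is constant only if $\X$ is a cone with vertex $x$.
\item Tangent cones exist and are entire minimizers. A tangent cone to a cone at $x\ne0$ is the product of $\R x$ and a minimizing cone in $x^\perp$.
\end{itemize}

Let $\K$ be a standard cone. For $l\notin I$, let $p_l$ be the image of the point of ${\rm conv}\{q_i\}_{i\in I}$ nearest to $q_l$ under the isometry $q_i\mapsto p_i$. By affine independence,
\begin{equation}\label{eq:strict}
|p_l-p_j|<c_{lj}\qquad\text{whenever }l\notin I\text{ and }j\ne l.
\end{equation}
The \emph{excess} of $\X$ with respect to $\K$ is
\begin{equation}\label{eq:excess}
E(\X,\K;A)=\sum_{j<k}\int_{\X(j,k)\cap A}\big(c_{jk}-(p_k-p_j)\cdot\nu_{jk}\big)\,d\Hm^{n-1}=\pc(\X;A)-({\rm div}\,p_\X)(A),
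\end{equation}
where $p_\X=\sum_jp_j{\bf 1}_{\X(j)}$. If $j,k\in I$, the integrand equals $\frac12c_{jk}|\nu_{jk}-\nu_{jk}^\K|^2$, where $\nu^\K_{jk}=(p_k-p_j)/c_{jk}$. Otherwise it is bounded below by a positive constant. The last term in \eqref{eq:excess} depends only on the trace of $\X$ on $\pa A$, so in any comparison we may replace energy by excess. In particular, standard cones are entire minimizers.

\subsection{Preliminaries}
The first lemma is a case of Leonardi's theorem \cite{Leo01}, which has a short proof under \eqref{eq:eucl}.

\begin{lemma}[Two fluids]\label{lem:two}
There is $\delta>0$ with the following property. If $\X$ is a $\Lambda$-minimizer in $B_1$, $\Lambda\le1$, and the fluids other than $i$ and $j$ occupy volume at most $\delta$, then they are absent from $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $G$ be the union of the other chambers and $m(r)=|G\cap B_r|$. Use the points $p_l$ associated with $I=\{i,j\}$, and set $u=|p_\X-p_i|/c_{ij}\in[0,1]$. By \eqref{eq:strict}, $c_{ij}|Du|\le\pc(\X;\cdot)-\kappa P(G;\cdot)$ for some $\kappa>0$. In $B_r$, give the label $j$ to $\{u>t\}$ and the label $i$ to its complement, with $t\in(0,1)$ chosen by the coarea formula. This changes $\X$ only on $G$, so for a.e. $r$ we get $\kappa P(G;B_r)\le Cm'(r)+\Lambda m(r)$. If $\delta$ is small, the isoperimetric inequality gives $m^{(n-1)/n}\le Cm'$, and then $m(1/2)=0$.
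\end{proof}

\noindent Where only two fluids are present, the classical regularity theory applies \cite[Chapter 26]{Mag12}. Thus if $\Lambda$ is small and $\X$ is close in $B_1$ to a standard cone with $|I|=1$, then $\pa\X$ misses a smaller ball. If instead $|I|=2$, then in a smaller ball $\pa\X$ is the graph of a function $u$ with
\begin{equation}\label{eq:degiorgi}
\|\nabla u\|_{C^{0,1/4}}^2\le C\big(E(\X,\K;B_1)+\Lambda\big).
\end{equation}

\begin{lemma}[Zero excess]\label{lem:zero}
If $E(\X,\K;B)=0$ for a ball $B$ in which all the fluids of $I$ are present, then $\X$ coincides in $B$ with a translate of $\K$.
\end{lemma}

\begin{proof}
By \eqref{eq:strict} no other fluid is present, and $Dp_\X=\sum c_{jk}\nu_{jk}\otimes\nu_{jk}\,\Hm^{n-1}|_{\X(j,k)}$ is symmetric and nonnegative. Hence $p_\X$ is the gradient of a convex function, necessarily of the form $\max_{i\in I}(p_i\cdot x+b_i)$. The $p_i$ are affinely independent, so a translation makes the $b_i$ equal.
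\end{proof}

\begin{lemma}[Planar cones]\label{lem:planarcones}
Every minimizing cone in $\R^2$ is standard.
\end{lemma}

\begin{proof}
Let the cone have $k\ge3$ sectors, the other cases being clear. Write $\bar q_a$ for the point $q_j$ of the fluid in the $a$-th sector. Stationarity says that the unit vectors along the rays, multiplied by their weights, sum to zero. Rotated by $90^\circ$, they are therefore the sides of a strictly convex polygon $\bar p_1,\dots,\bar p_k$ with $|\bar p_{a+1}-\bar p_a|=|\bar q_{a+1}-\bar q_a|=:c_a$. If $k=3$ the cone is standard, so assume $k\ge4$.

Move the junction of the two rays bounding the $a$-th sector a short distance into that sector, along their resultant, and join it to the origin by a segment. The first variation of this competitor gives $|\bar q_{a+1}-\bar q_{a-1}|\ge|\bar p_{a+1}-\bar p_{a-1}|$. Thus the polygon $\bar q$ turns at each vertex by no more than $\bar p$ does.

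We conclude by Schur's argument. Let $-\pi<\phi_1<\dots<\phi_{k-1}<\pi$ be the angles from $\bar p_k-\bar p_1$ to the sides $\bar p_{a+1}-\bar p_a$, so that $\phi_1<0<\phi_{k-1}$. There is a $1$-Lipschitz curve $\tau:[\phi_1,\phi_{k-1}]\to\mathbb S^{J-2}$ with $c_a\tau(\phi_a)=\bar q_{a+1}-\bar q_a$, and
\[
|\bar q_k-\bar q_1|\ge\sum_{a<k}c_a\,\tau(\phi_a)\cdot\tau(0)\ge\sum_{a<k}c_a\cos\phi_a=|\bar p_k-\bar p_1|=|\bar q_k-\bar q_1|.
\]
Equality in the second step gives $\tau(\phi)=\tau(0)\cos\phi+e_\pm\sin\phi$ for $\pm\phi\ge0$, with unit vectors $e_\pm\perp\tau(0)$. Equality in the first gives $e_+=e_-$. So the $\bar q_a$ are $k\ge4$ distinct coplanar points, contradicting \eqref{eq:eucl}.
\end{proof}

We next describe the linearized problem on a standard cone $\K$ in $\R^3$ with $|I|\in\{3,4\}$. Let $\nu$ denote the normal $\nu^\K_{jk}$ on each face. A family $w=\{w_{jk}\}$ of $H^1$ functions on the faces, with $w_{kj}=-w_{jk}$, is \emph{admissible} if
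\[
c_{ij}w_{ij}+c_{jk}w_{jk}+c_{ki}w_{ki}=0\qquad\text{on the edge between the fluids }i,j,k.
\]
This means that on each edge $w=W\cdot\nu$ for a vector $W$ common to the three faces. The admissible functions which are constant on each face are exactly the functions $z\cdot\nu$ with $z\in\R^3$. We set $\D(w;A)=\frac12\sum_{j<k}c_{jk}\int_{\K(j,k)\cap A}|\nabla w_{jk}|^2$.

\begin{lemma}[Linear decay]\label{lem:linear}
There is $\omega>1$ with the following property. If $w$ minimizes $\D$ in $B_{1/3}$ among admissible functions with the same boundary values, then for some skew-symmetric matrix $S$,
\[
\D(w-Sx\cdot\nu;B_s)\le Cs^{2\omega}\D(w;B_{1/3})\qquad\text{for all }s\le1/3 .
\]
\end{lemma}

\begin{proof}
Suppose $|I|=3$. Orient the faces cyclically, and use on each the coordinates $(\rho,t)$, where $\rho$ is the distance to the edge. The weighted sum of the three functions extends by odd reflection to a harmonic function, and their differences do so by even reflection. Hence the linear part of $w$ on the face $F$ is $b_Ft+\kappa\rho$, with $\kappa$ independent of $F$ and $\sum c_Fb_F=0$. This is of the form $Sx\cdot\nu$, and we may take $\omega=2$.

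Suppose $|I|=4$. We separate variables, writing $w=\sum r^{\omega_m}w_m$, where $w_m''+\omega_m^2w_m=0$ on the six arcs of $\pa\K\cap\mathbb S^2$. Orient each arc by a unit tangent $\tau$ with $\nu=x\times\tau$. Reversing $\tau$ changes the sign of $w_m$, so $v=w_m'$ does not depend on the orientation. The natural boundary condition says that $v$ is continuous at the vertices. Admissibility says that the weighted sum of its outgoing derivatives vanishes. So if $\omega_m>0$, then $v$ is an eigenfunction, with eigenvalue $\omega_m^2$, of the form $\sum c_F\int (v')^2$ on continuous functions.

Each arc is shorter than $\pi$, so the Rayleigh quotient exceeds $1$ on functions vanishing at the four vertices. Hence at most four eigenvalues are $\le1$. They are accounted for by the constants and by the linear functions $v=a\cdot x$, and the latter correspond to $w_m=(a\times x)\cdot\nu$. Thus every $\omega_m\le1$ belongs to a constant or to a rotation, and we let $\omega$ be the next exponent.
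\end{proof}

\section{Regularity near standard cones}\label{sec:reg}

The goal of this section is the following theorem.

\begin{theorem}[Regularity near standard cones]\label{thm:epsreg}
Let $\X_k$ be $\Lambda_k$-minimizers in $B_4\subset\R^3$, with $\Lambda_k\to0$, converging to a standard cone $\K$. Then for large $k$, $\X_k$ obeys Plateau's laws in $B_1$ and contains only the fluids of $\K$ there. Its surfaces and curves correspond one-to-one to the faces and edges of $\K$ and converge to them in $C^1$.
\end{theorem}

\noindent For $|I|\le2$ this follows from Lemma \ref{lem:two}. We prove it for $|I|=3$ and then for $|I|=4$, starting with its planar analogue.

\begin{lemma}[Planar triple junctions]\label{lem:planarreg}
Fix $\Lambda$, and let $\Z_k$ be $\Lambda$-minimizers in $B_1\subset\R^2$ converging to a standard cone $\K$ with $|I|=3$. Then for large $k$ the interface of $\Z_k$ in $B_{1/2}$ consists of three arcs issuing from one point and separating the fluids of $I$. These arcs converge in $C^1$ to the rays of $\K$.
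\end{lemma}

\begin{proof}
Fix a small $\delta$. Suppose that $\Z=\Z_k$ is $\delta$-close in $B_r(y)$ to $y+\K'$, where $\K'$ is a rotation of $\K$, and that $\Lambda r$ is small. By Lemma \ref{lem:two} and \eqref{eq:degiorgi}, in $B_{3r/4}(y)\setminus B_{r/20}(y)$ the interface consists of three arcs close to the rays. By the inverse function theorem, some nearby rigid copy $y'+\K''$ has the same trace as $\Z$ on $\pa B_{r/2}(y)$, with $|y'-y|\le r/100$. Comparing with it gives $E(\Z,\K'';B_{r/2}(y))\le C\Lambda r^2$.

By compactness and Lemma \ref{lem:zero}, if $\Lambda r$ is small enough in terms of $\delta$, then $\Z$ is $\delta$-close to $y'+\K''$ in $B_{r/4}(y')$. We may therefore iterate, starting from a fixed small ball centered at the origin. The centers converge, and the annuli cover a punctured neighborhood of their limit. So the interface consists of three arcs ending at that point. Their curvature is at most $C\Lambda$ and they converge to the rays in the Hausdorff distance, hence in $C^1$.
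\end{proof}

For a $\Lambda$-minimizer in $\R^3$, set
\[
\E(\X,\K;x,r)=r^{-2}E(\X,\K;B_r(x))+(\Lambda r)^{1/2}.
\]
Fix $\alpha$ with $4\alpha=\min\{1/2,2\omega-2\}$, where $\omega$ is the least of the exponents given by Lemma \ref{lem:linear} for the finitely many sets $I$.

\begin{lemma}[Excess decay]\label{lem:decay}
Let $\K$ be a standard cone with $|I|\in\{3,4\}$. If $|I|=4$, assume Theorem \ref{thm:epsreg} for $|I|=3$. There is $C_0$ such that for each $\theta\in(0,1/20)$ there is $\delta>0$ with the following property. If $\X$ is a $\Lambda$-minimizer in $B_1$ which is $\delta$-close to $\K$, and $\E(\X,\K;0,1)\le\delta$, then for some rotation $\K'$ of $\K$,
\[
\E(\X,\K';0,\theta)\le C_0\theta^{4\alpha}\E(\X,\K;0,1).
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails along a sequence $\X_k\to\K$ with $0<\E_k:=\E(\X_k,\K;0,1)\to0$. We pass to subsequences without relabeling. If $|I|=4$, let $D_r=B_r$. If $|I|=3$, take the edge to be the $x_3$-axis and let $D_r=\{|x'|<r,\ |x_3|<r\}$, where $x'=(x_1,x_2)$.

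\medskip

\noindent{\it Step one}: We linearize. Over compact subsets of the open faces, $\pa\X_k$ is eventually the graph of a function $u_k$ satisfying \eqref{eq:degiorgi}. Fix a point $y_F\in B_{1/4}$ in each face $F$, and let $h_k$ be the vector of the heights of the points of $\pa\X_k$ above the $y_F$. After translating $\X_k$ by a vector tending to zero, we may assume that $h_k$ is orthogonal to all vectors $(z\cdot\nu_F)_F$. Set $\e_k^2=\E_k+|h_k|^2$ and $\mu=\lim\E_k/\e_k^2$. Note that $\Lambda_k\le\E_k^2=o(\e_k^2)$.

By \eqref{eq:degiorgi}, $u_k/\e_k\to w$ in $C^1_{\rm loc}$ on the open faces, and
\begin{equation}\label{eq:lsc}
\D(w;D_r)\le\liminf\e_k^{-2}E(\X_k,\K;D_r)\le\mu\qquad\text{for }r\le1/2 .
\end{equation}
The vector $h=(w(y_F))_F$ is orthogonal to all $(z\cdot\nu_F)_F$, and $\mu+|h|^2=1$.

\medskip

\noindent{\it Step two}: We regularize the boundary values. Let $G=\pa\K\cap\pa D_r$. We claim that for a.e. $r<1/2$ there are a subsequence and a constant $C$ such that the following holds for each $\sigma\in(0,1)$. For large $k$ there are partitions $\widetilde\Z_k$ of $\pa D_r$ and maps $Y_k:G\to\R^3$, with $Y_k\to0$ in the Lipschitz norm, such that ${\rm id}+Y_k$ maps $G$ onto the interface of $\widetilde\Z_k$, respecting labels, and
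\begin{equation}\label{eq:bdry}
\Hm^2(\widetilde\Z_k\Delta\X_k|_{\pa D_r})\le C\sigma\e_k^2,\qquad\|Y_k\cdot\nu\|_{H^1(G)}\le C\e_k .
\end{equation}

If $|I|=4$, then Theorem \ref{thm:epsreg} for $|I|\le3$ shows that $\pa\X_k\cap\pa B_r$ converges to $G$ in $C^1$. We take $\widetilde\Z_k$ to be the trace of $\X_k$. The function $Y_k\cdot\nu$ is the height of the curve above the corresponding face. For a.e. $r$ its derivative is $O(\e_k)$ in $L^2$ along a subsequence, by the coarea formula and Fatou's lemma. Its values are $O(\e_k)$ at the midpoints of the arcs, by step one. This gives \eqref{eq:bdry}.

If $|I|=3$, step one takes care of the lateral boundary, and we need only treat the discs $\{x_3=\pm r\}$. The vectors $p_k-p_j$ are horizontal, so the planar excess of the slices, integrated in $x_3$, is at most the excess of $\X_k$. Hence for a.e. $r$, along a subsequence, the slices $\Z_k$ converge to the cross-section of $\K$ and have planar excess at most $C\e_k^2$. Let $\Z_k^*$ minimize
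\[
\pc(\,\cdot\,;\{|x'|\le r\})+\sigma^{-1}|\,\cdot\,\Delta\Z_k|
\]
among planar partitions equal to $\Z_k$ outside the disc. Comparing with $\Z_k$, we find
\[
E(\Z_k^*,\K;\{|x'|\le r\})+\sigma^{-1}|\Z_k^*\Delta\Z_k|\le C\e_k^2 .
\]
Since $\Z_k^*$ is a $\sigma^{-1}$-minimizer, Lemma \ref{lem:planarreg} shows that in $\{|x'|<r/2\}$ it consists of three arcs, $C^1$-close to the rays. The derivatives of their heights are $O(\e_k)$ in $L^2$. On the annulus $\{r/4<|x'|<r/2\}$, both $\Z_k$ and $\Z_k^*$ are graphs, whose heights differ by $O(\e_k^2)$ in $L^1$. So the heights of $\Z_k^*$ are $O(\e_k)$ as well. We define $\widetilde\Z_k$ by interpolating these graphs with a fixed cut-off function, so that it equals $\Z_k^*$ inside the annulus and $\Z_k$ outside. This does not increase the distance to $\Z_k$, and the claim follows.

By \eqref{eq:bdry}, $Y_k\cdot\nu/\e_k\to w$ uniformly on $G$. In particular $w\in H^1(G)$, and $w$ satisfies the admissibility condition at the triple points of $G$. This holds for a.e. $r$, so $w$ is admissible in $D_{1/2}$. If $\mu=0$, then $w=z\cdot\nu$ for some $z$ by \eqref{eq:lsc}, and so $h=0$, which is impossible. Thus $\mu>0$.

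\medskip

\noindent{\it Step three}: We build competitors. Let $r$ be as in step two, let $v$ be admissible with $v=w$ on $G$, and let $S$ be skew-symmetric. We claim that
\begin{equation}\label{eq:limsup}
\limsup\e_k^{-2}E(\X_k,e^{\e_kS}\K;D_r)\le\D(v-Sx\cdot\nu;D_r).
\end{equation}
Let $x^*$ be the radial projection of $x$ to $\pa D_r$. Let $\zeta$ be a cut-off function equal to $1$ on $\pa D_r$ and to $0$ on $D_{(1-\tau)r}$, with $|\nabla\zeta|\le C/\tau$. Given a Lipschitz vector field $W$ on $\pa\K\cap\overline{D_r}$, put
\[
W_k(x)=\e_kW(x)+\zeta(x)\,(Y_k-\e_kW)(x^*).
\]
Then $W_k\to0$ in the Lipschitz norm, and we extend $W_k$ to $\R^3$ with the same property. The partition $\K_k=({\rm id}+W_k)(\K)$ has trace $\widetilde\Z_k$ on $\pa D_r$. By minimality and \eqref{eq:bdry},
\[
E(\X_k,e^{\e_kS}\K;D_r)\le E(\K_k,e^{\e_kS}\K;D_r)+C\sigma\e_k^2+C\Lambda_k .
\]
On each face, the height of $x+W_k(x)$ above the rotated plane is $W_k\cdot\nu-\e_kSx\cdot\nu$, up to an error $o(\e_k)$ in the Lipschitz norm. So the excess on the right is $\D(W_k\cdot\nu-\e_kSx\cdot\nu;D_r)+o(\e_k^2)$. By \eqref{eq:bdry}, the term containing $\zeta$ contributes to $\limsup\e_k^{-1}\D^{1/2}$ at most
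\[
C\tau^{1/2}\big(1+\|W\cdot\nu\|_{H^1(G)}\big)+C\tau^{-1/2}\|w-W\cdot\nu\|_{L^2(G)} .
\]
To obtain \eqref{eq:limsup}, let $W\cdot\nu\to v$ in $H^1$, both on the faces and on $G$, and then let $\tau,\sigma\to0$.

Such fields $W$ exist. Subtracting a cut-off of $w(x^*)$, which is approximated by approximating $w$ on $G$, we reduce to the case where $v=0$ on $G$. We may then assume that $v$ vanishes near $G$ and near the origin, since points have zero capacity. Near an edge we mollify the weighted sum and the differences of the three components, after odd and even reflection respectively. A smooth admissible triple is the normal part of a Lipschitz field.

\medskip

\noindent{\it Step four}: By \eqref{eq:lsc} and \eqref{eq:limsup} with $S=0$ and $r>1/3$, $w$ minimizes $\D$ in $B_{1/3}$. Take $S$ from Lemma \ref{lem:linear}, and apply \eqref{eq:limsup} with $v=w$ and some $r\in(2\theta,3\theta)$. For large $k$, $D_r$ contains the ball of radius $\theta$ about the original center. Since $\mu>0$, the excess of $\X_k$ in that ball with respect to $e^{\e_kS}\K$ is at most $C\theta^{2\omega}\E_k$ for large $k$, with $C$ independent of $\theta$. Also $(\Lambda_k\theta)^{1/2}\le\theta^{1/2}\E_k$. This is a contradiction if $C_0>C+1$.
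\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:epsreg}]
Let $|I|\in\{3,4\}$, and write $\X=\X_k$ with $k$ large. By the convergence of the energies, its excess in $B_3$ is as small as we wish.

\medskip

\noindent{\it Step one}: We iterate Lemma \ref{lem:decay}. Fix $\theta$ with $4C_0\theta^{4\alpha}\le(\theta/2)^{2\alpha}$, let $r_m=(\theta/2)^m$, and fix a small $\delta_0$. Suppose that $\X$ is $\delta_0$-close to $x_m+\K_m$ in $B_{r_m}(x_m)$, where $\K_m$ is a rotation of $\K$, and that $\E_m=\E(\X,\K_m;x_m,r_m)$ is small.

By compactness and Lemma \ref{lem:zero}, $\X$ is $\eta(\E_m)$-close in this ball to $x_{m+1}+\K_m$ for some $x_{m+1}\in B_{r_m/4}(x_m)$, where $\eta(t)\to0$ as $t\to0$. Lemma \ref{lem:decay}, applied in $B_{r_m/2}(x_{m+1})$, gives $\K_{m+1}$ with $\E_{m+1}\le(\theta/2)^{2\alpha}\E_m$. Both excesses control the normals to the faces in $B_{r_{m+1}}(x_{m+1})$, so $\K_m$ and $\K_{m+1}$ differ by a rotation of size $C\E_m^{1/2}$. The hypotheses therefore hold at step $m+1$, with a closeness constant that tends to zero with $\E_m$.

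If $|I|=4$, we start at $x_0=0$. If $|I|=3$, we start at $x_0=(0,0,t)$ for any $|t|\le2$. In this case $x_{m+1}$ is determined only up to a translation along the edge of $\K_m$, which stays nearly vertical, and we choose it in the plane $\{x_3=t\}$.

In the limit we obtain a point $x$ and a rotation $\K^x$ of $\K$ such that, for all $r\le1/2$,
\begin{equation}\label{eq:allscales}
\X\text{ is $\eta_r$-close to }x+\K^x\text{ in }B_r(x),\qquad\E(\X,\K^x;x,r)\le C\E_0\,r^{2\alpha}.
\end{equation}
Here $\eta_r\to0$ as $r\to0$. As $k\to\infty$ we have $\sup_r\eta_r\to0$, $x\to x_0$ and $\K^x\to\K$, uniformly in $t$.

\medskip

\noindent{\it Step two}: Let $|I|=3$, and call $x(t)$ the point found at height $t$. We apply Lemma \ref{lem:two} and \eqref{eq:degiorgi} at every scale in \eqref{eq:allscales}. Outside a thin double cone about the edge of $x(t)+\K^{x(t)}$, only the fluids of $I$ are present, and they are separated by three graphs. At a point $y$ of these graphs, the normal differs from that of $\K^{x(t)}$ by at most $C\E_0^{1/2}|y-x(t)|^\alpha$, with the corresponding H\"older bound at that scale. This description covers every point near $x(t)$ of the plane $\{x_3=t\}$ other than $x(t)$, and hence, as $t$ varies, the complement of $\{x(t)\}$.

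It follows that $x(s)$ lies in the double cone at $x(t)$. The aperture of this cone tends to zero with the scale, so $t\mapsto x(t)$ is differentiable and tangent to the edge of $\K^{x(t)}$. Comparing \eqref{eq:allscales} at $x(t)$ and $x(s)$ at a scale comparable to $|t-s|$, we see that the two cones differ by a rotation of size $C\E_0^{1/2}|t-s|^\alpha$. Thus the curve is $C^{1,\alpha}$, and the normals of the three surfaces are $C^{0,\alpha}$ up to it. This proves the theorem for $|I|=3$.

If $|I|=4$, we apply the cases $|I|\le3$ on every annulus $B_r(x)\setminus B_{r/4}(x)$. By \eqref{eq:allscales} and the estimates just obtained, in that annulus the normals and tangents differ from those of $\K^x$ by at most $C\E_0^{1/2}r^\alpha$, with the corresponding H\"older bounds. So the six surfaces and the four curves are $C^{1,\alpha}$ up to $x$.
\end{proof}

\section{Proof of Theorems \ref{thm:plateau} and \ref{thm:bernstein}}\label{sec:proof}

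We first note a consequence of flatness. Suppose that the interface of a partition of $\R^3$ is a locally finite union of flat faces, and that along each edge the normals, taken in cyclic order, satisfy $\sum c_{jk}\nu_{jk}=0$. Call the components of the complement \emph{cells}. We can assign a vector to each cell so that it jumps by $c_{jk}\nu_{jk}$ across each face. Indeed, the jumps sum to zero along a small loop about an edge, and such loops generate the homology of the complement of the edges. The derivative of the resulting vector field is symmetric and nonnegative. So the field is the gradient of a convex, piecewise affine function $\psi$ with
\begin{equation}\label{eq:potential}
\Delta\psi=\pc(\X;\cdot).
\end{equation}
The cells are the interiors of the maximal sets on which $\psi$ is affine.

\begin{proposition}[Entire minimizers with standard singularities]\label{prop:flat}
An entire minimizer $\X$ in $\R^3$ all of whose tangent cones are standard is a translate of a standard cone.
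\end{proposition}

\begin{proof}
\noindent{\it Step one}: We show that the faces are flat. By Theorem \ref{thm:epsreg}, $\X$ obeys Plateau's laws. Its faces are minimal, and their outer conormals satisfy $\sum_Fc_F\eta_F=0$ along the triple curves. Three $C^{1,\alpha}$ minimal surfaces meeting along a common boundary at constant nonzero angles are smooth up to that boundary, by the theorem of Kinderlehrer-Nirenberg-Spruck \cite[Section 5]{KNS}.

Let $Y$ be a continuous vector field on $\pa\X$ which is smooth on each closed face, compactly supported away from the quadruple points, and normal to the triple curves. On a face $F$ write $f=Y\cdot\nu$, and on $\pa F$ write $g=Y\cdot\eta_F$. Let $A$ be the second fundamental form of $F$ and $\vec\kappa$ the curvature vector of $\pa F$. Under $x\mapsto x+tY$, the second variation of the area of $F$ is
\begin{equation}\label{eq:second}
\int_F\big(|\nabla f|^2-|A|^2f^2\big)-\int_{\pa F}\big((\vec\kappa\cdot\eta_F)\,g^2+2(\vec\kappa\cdot\nu)fg\big).
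\end{equation}
The weighted sum of these quantities over the faces is nonnegative.

Let $\varphi\in C_c^\infty(\R^3)$ vanish near the quadruple points, and let $\{e_l\}$ be an orthonormal basis of $\R^{J-1}$. We choose $Y_l$ whose normal component on $\X(j,k)$ is
\[
f_l=\varphi\;e_l\cdot(q_k-q_j)/c_{jk}.
\]
To see that this is possible, consider a point $x$ of a curve between the fluids $i,j,k$. There is a linear isometry $R_x$ from the direction plane of the triangle $q_iq_jq_k$ onto the normal plane of the curve, which takes each side $q_k-q_j$ to $c_{jk}\nu_{jk}$. We set $Y_l(x)=\varphi R_x\pi e_l$, where $\pi$ is the orthogonal projection onto the direction plane, and extend the tangential components smoothly into the faces.

On the curves, $\sum_lY_l\otimes Y_l$ is $\varphi^2$ times the identity of the normal plane. Hence $\sum_lg_l^2=\varphi^2$ and $\sum_lf_lg_l=0$. After summing \eqref{eq:second} over $l$ and $F$, the boundary integrand is $\varphi^2\,\vec\kappa\cdot\sum_Fc_F\eta_F=0$, and we are left with
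\[
\sum_Fc_F\int_F|A|^2\varphi^2\le\sum_Fc_F\int_F|\nabla\varphi|^2 .
\]
Since $\pc(\X;B_r(x))\le Cr^2$, logarithmic cut-offs at infinity and at the isolated quadruple points give $A\equiv0$.

\medskip

\noindent{\it Step two}: We construct a folding. Let $\psi$ be as in \eqref{eq:potential}. Since $\psi$ is convex and $\Delta\psi(B_R)\le CR^2$, it is Lipschitz. By Plateau's laws, each subdifferential $\pa\psi(x)$ is a simplex congruent to the one spanned by the points $q_j$ of the fluids present at $x$.

There are finitely many cells. To see this, subtract a linear function and regard $\psi$ as a function on the direction space $V$ of the affine hull of its gradients. In $V$ no cell contains a line, so each closed cell has an extreme point. At such a point $\pa\psi$ is a simplex of dimension $\dim V$. These simplices have disjoint interiors, have volume bounded below, and lie in a bounded set, so there are finitely many of them.

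Thus $\psi=\max_a(\bar p_a\cdot x+b_a)$, where $a$ runs over the cells, and the simplices $\pa\psi(x)$ triangulate the convex hull $\Pi$ of the $\bar p_a$. Let $\bar q_a$ be the point $q_j$ of the fluid in the cell $a$. The map $\bar p_a\mapsto\bar q_a$ extends to a continuous map on $\Pi$ which is an isometry on each simplex. Since $\Pi$ is convex,
\begin{equation}\label{eq:short}
|\bar q_a-\bar q_{a'}|\le|\bar p_a-\bar p_{a'}|\qquad\text{for all }a,a'.
\end{equation}

\medskip

\noindent{\it Step three}: We show that equality always holds in \eqref{eq:short}. Suppose that it is strict for a pair $a_1,a_2$. Let $b'_a=1$ for $a\in\{a_1,a_2\}$ and $b_a'=0$ otherwise. Let $\varphi_R$ be the logarithmic cut-off which equals $1$ on $B_R$ and $0$ outside $B_{R^2}$. Assign to each point $x$ the index $a$ which maximizes
\[
\bar p_a\cdot x+b_a+\varphi_R(x)(b_a'-b_a).
\]
Let $\X_R$ be the partition given by the fluids of these indices, and $\bar p_R$ the corresponding piecewise constant vector field. Then $\X_R=\X$ and $\bar p_R=\nabla\psi$ outside $B_{R^2}$.

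Near the origin, the regions of $a_1$ and $a_2$ share a piece of plane which does not depend on $R$. So by \eqref{eq:short} there is $\gamma>0$, independent of $R$, such that on $B=B_{2R^2}$
\[
\pc(\X_R;B)\le|D\bar p_R|(B)-\gamma .
\]
The interface between the indices $a$ and $a'$ lies in a Lipschitz graph of slope $O(|\nabla\varphi_R|)$ over the plane $(\bar p_a-\bar p_{a'})^\perp$. Therefore
\[
|D\bar p_R|(B)\le({\rm div}\,\bar p_R)(B)+\frac C{\log R}=\Delta\psi(B)+\frac C{\log R}=\pc(\X;B)+\frac C{\log R}.
\]
For large $R$ this contradicts minimality.

The points $\bar p_a$ are thus congruent to distinct points among the $q_j$, and so they are affinely independent. A translation makes the $b_a$ equal, and $\X$ becomes a standard cone.
\end{proof}

\begin{proposition}[Classification of cones]\label{prop:cones}
Every minimizing cone in $\R^3$ is standard.
\end{proposition}

\begin{proof}
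Suppose not, and let $\Theta_*$ be the infimum of the densities of the non-standard minimizing cones. By Theorem \ref{thm:epsreg}, a minimizing cone close to a standard cone is standard. So $\Theta_*$ is attained by a non-standard cone $\C$. Note that any point of a minimizer with density less than $\Theta_*$ has a standard tangent cone.

\medskip

\noindent{\it Step one}: We describe $\C$. By Lemma \ref{lem:planarcones}, $\C$ has no translation invariance, and its tangent cones away from the origin are standard with $|I|\le3$. By monotonicity their densities are less than $\Theta_*$. By Theorem \ref{thm:epsreg}, $\pa\C\cap\mathbb S^2$ is a finite geodesic net with triple junctions, of weighted length $2\Theta_*$. The function $\psi$ in \eqref{eq:potential} can be taken to be $\max_a\bar p_a\cdot x$, where the $\bar p_a$ are the vertices of a three-dimensional polytope with triangular facets. There are at least five vertices, since otherwise $\C$ would be standard. We may therefore choose numbers $\beta_a$ which are not the values of an affine function at the $\bar p_a$.

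Next, $\C$ is the only minimizer of $\pc(\,\cdot\,;\overline{B_1})$ among partitions equal to $\C$ outside $B_1$. Indeed, any such minimizer is an entire minimizer with blow-down $\C$. By Proposition \ref{prop:flat} it has a point of density at least $\Theta_*$. By monotonicity it is a cone with that vertex, and so it equals $\C$.

\medskip

\noindent{\it Step two}: We remove the singularity. Let $\C_t$ be the partition whose cells are those of $\max_a(\bar p_a\cdot x+t\beta_a)$, with the same fluids as before. Since the facets are triangles, for small $t$ its trace on $\mathbb S^2$ is a net $\gamma_t$ of circular arcs, with the same combinatorics as $\gamma_0$, depending smoothly on $t$. Let $\X_t$ minimize $\pc(\,\cdot\,;\overline{B_1})$ among partitions equal to $\C_t$ outside $B_1$. By step one, $\X_t\to\C$ as $t\to0$. We claim that for small $t\ne0$,
\begin{equation}\label{eq:drop}
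\Theta(\X_t,x)<\Theta_*\qquad\text{for all }x\in\overline{B_{1/2}}.
\end{equation}
By upper semicontinuity, it suffices to consider $x$ near the origin.

Let $L(t,x)$ be the weighted length of the radial projection of $\gamma_t$ to the unit sphere centered at $x$. Let $\widetilde\X$ equal $\X_t$ in $B_1$ and, outside $B_1$, the cone with vertex $x$ over the trace of $\C_t$. The minimization problem depends only on this trace. So $\widetilde\X$ is minimizing among partitions which agree with it outside $B_1$.

For $\phi\ge0$ smooth with compact support, the forward flow of $-\phi(|y-x|)(y-x)$ leaves $\widetilde\X$ unchanged outside $B_1$. Hence the first variation of $\widetilde\X$ along $\phi(|y-x|)(y-x)$ is nonpositive. Letting $\phi$ approximate ${\bf 1}_{[0,\rho]}$, we find that $m(\rho)=\pc(\widetilde\X;B_\rho(x))$ satisfies $2m\le\rho\,m'$ in the sense of distributions. So $m(\rho)/\rho^2$ is increasing on $(0,\infty)$, and
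\[
\Theta(\X_t,x)\le\lim_{\rho\to\infty}m(\rho)/\rho^2=L(t,x)/2 .
\]

The function $L$ is smooth near $(0,0)$, and its gradient vanishes there because $\gamma_0$ is stationary. To first order, the normal displacement of the projected arc between the cells $a$ and $a'$ is the constant
\[
f_{aa'}=\frac{t(\beta_a-\beta_{a'})+(\bar p_a-\bar p_{a'})\cdot x}{|\bar p_a-\bar p_{a'}|}.
\]
The second variation of the length of a geodesic in $\mathbb S^2$ is $\int\big((f')^2-f^2\big)$, plus endpoint terms which cancel by the balance at the junctions. Therefore
\[
L(t,x)=2\Theta_*-\frac12\sum\ell_{aa'}f_{aa'}^2+O\big((|t|+|x|)^3\big),
\]
where the sum is over the arcs of $\gamma_0$ and the $\ell_{aa'}>0$ are their weighted lengths. If all $f_{aa'}$ vanish, then $t\beta_a+\bar p_a\cdot x$ is independent of $a$, which forces $t=0$ and $x=0$. So the quadratic form is positive definite, and \eqref{eq:drop} follows.

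\medskip

\noindent{\it Step three}: We blow up. The standard cones have finitely many densities, so we can choose $\eta>0$ such that none of them lies in $[\Theta_*-3\eta,\Theta_*)$. Let $\theta_t(x,r)=r^{-2}\pc(\X_t;B_r(x))$. By step one and compactness, there is $r_0\in(0,1/4)$ such that for small $t$,
\[
\theta_t(x,r_0)<\Theta_*-2\eta\qquad\text{whenever }1/4\le|x|\le1/2 .
\]
For small $t\ne0$, define
\[
r_t=\inf\Big\{r\le r_0:\ \sup_{|x|\le1/2}\theta_t(x,r)\ge\Theta_*-\eta\Big\}.
\]
By \eqref{eq:drop}, all densities of $\X_t$ in $\overline{B_{1/2}}$ are less than $\Theta_*-3\eta$, so $r_t>0$. Since $\X_t\to\C$, we have $r_t\to0$. Choose $x_t\in\overline{B_{1/2}}$ with $\theta_t(x_t,2r_t)\ge\Theta_*-2\eta$. Then $|x_t|<1/4$.

A subsequence of $(\X_t-x_t)/r_t$ converges to an entire minimizer $\X$. By the definition of $r_t$, its density is at most $\Theta_*-\eta$ at every point. So all its tangent cones are standard, and by Proposition \ref{prop:flat} it is a translate of a standard cone. The density of this cone is at most $\Theta_*-\eta$. By the choice of $x_t$ and monotonicity, it is at least $\Theta_*-2\eta$. This contradicts the choice of $\eta$.
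\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:plateau} and \ref{thm:bernstein}]
By Proposition \ref{prop:cones}, every tangent cone to a $\Lambda$-minimizer is standard. Theorem \ref{thm:plateau} follows by applying Theorem \ref{thm:epsreg} to a blow-up sequence. Theorem \ref{thm:bernstein} follows from Proposition \ref{prop:flat} and the minimality of the standard cones.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:NM}]
By Almgren's volume fixing variations, there are $\Lambda$ and $\rho>0$ such that $\X$ is a $\Lambda$-minimizer in every ball of radius $\rho$; see \cite[Remark 4.2]{BroNov}. So Theorem \ref{thm:plateau} applies.

If \eqref{eq:density} fails, there are $j$, points $y_k\in\pa\X(j)$ and radii $r_k\to0$ such that $r_k^{-3}|\X(j)\cap B_{r_k}(y_k)|\to0$. A subsequence of $(\X-y_k)/r_k$ converges to an entire minimizer in which the fluid $j$ is absent from $B_1$. By Theorem \ref{thm:bernstein}, near the origin this limit coincides with a standard cone, and $j$ is not one of its fluids. By Theorem \ref{thm:epsreg}, for large $k$ the fluid $j$ is then absent from a neighborhood of $y_k$. This contradiction proves \eqref{eq:density}. A chamber of finite volume satisfying \eqref{eq:density} is bounded.

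Since the proper chambers are bounded, blow-downs of $\X$ exist and are minimizing cones \cite[Corollary 4.6]{BroNov}. They are standard by Theorem \ref{thm:bernstein}. Outside a ball, $\X$ is a minimizer. So by Theorem \ref{thm:epsreg}, for all large $R$ the fluids present in $B_{4R}\setminus B_R$ are those of a nearby standard cone, and each of them is present in every sphere of that annulus. As these annuli overlap, this set of fluids does not depend on $R$. It therefore consists exactly of the improper chambers, and $M\le4$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABV} S.~Alama, L.~Bronsard, and S.~Vriend. The standard lens cluster in $\R^2$ uniquely minimizes relative perimeter. arXiv:2307.12200.
\bibitem{Alm76} F.~J. Almgren, Jr. Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints. \emph{Mem. Amer. Math. Soc.} 4(165), 1976.
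\bibitem{Bra91} K.~A. Brakke. Minimal cones on hypercubes. \emph{J. Geom. Anal.} 1, 1991.
\bibitem{BNNS} L.~Bronsard, R.~Neumayer, M.~Novack, and A.~Skorobogatova. On the non-uniqueness of locally minimizing clusters via singular cones. arXiv:2507.13995.
\bibitem{BroNov} L.~Bronsard and M.~Novack. An infinite double bubble theorem. arXiv:2401.08063.
\bibitem{CasLih} M.~Caselli and Z.~Lihn. Tetrahedral points and classification of Almgren-minimizing sets in $\R^3$. arXiv:2610.24362.
\bibitem{CicLeo} M.~Cicalese and G.~P. Leonardi. A selection principle for the sharp quantitative isoperimetric inequality. \emph{Arch. Ration. Mech. Anal.} 206, 2012.
\bibitem{CES} M.~Colombo, N.~Edelen, and L.~Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.} 120, 2022.
\bibitem{DHMSS} C.~De Lellis, J.~Hirsch, A.~Marchese, L.~Spolaor, and S.~Stuvard. Area minimizing hypersurfaces modulo $p$: a geometric free-boundary problem. Preprint, 2021.
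\bibitem{EWW} T.~Ekholm, B.~White, and D.~Wienholtz. Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$. \emph{Ann. of Math.} 155, 2002.
\bibitem{HarSim} R.~Hardt and L.~Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.} 362, 1985.
\bibitem{KNS} D.~Kinderlehrer, L.~Nirenberg, and J.~Spruck. Regularity in elliptic free boundary problems I. \emph{J. Analyse Math.} 34, 1978.
\bibitem{LawMor94} G.~Lawlor and F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166, 1994.
\bibitem{Leo01} G.~P. Leonardi. Infiltrations in immiscible fluids systems. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131, 2001.
\bibitem{Mag12} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem{MilNee} E.~Milman and J.~Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Ann. of Math.} 195, 2022.
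\bibitem{Mor98} F.~Morgan. Immiscible fluid clusters in $\R^2$ and $\R^3$. \emph{Michigan Math. J.} 45, 1998.
\bibitem{NNS} R.~Neumayer, M.~Novack, and A.~Skorobogatova. Minimizing clusters with prescribed asymptotic geometry. arXiv:2606.07468.
\bibitem{NPT} M.~Novaga, E.~Paolini, and V.~M. Tortorelli. Locally isoperimetric partitions. arXiv:2312.13709.
\bibitem{NPT25} M.~Novaga, E.~Paolini, and V.~M. Tortorelli. Existence of a non-standard isoperimetric triple partition. arXiv:2507.14112.
\bibitem{Sim93} L.~Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. \emph{J. Differential Geom.} 38, 1993.
\bibitem{Sul95} J.~M. Sullivan. Convex deltatopes in all dimensions, and polyhedral soap films. Preprint.
\bibitem{Tay73} J.~E. Taylor. Regularity of the singular sets of two-dimensional area-minimizing flat chains modulo 3 in $\R^3$. \emph{Invent. Math.} 22, 1973.
\bibitem{Tay76} J.~E. Taylor. The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces. \emph{Ann. of Math.} 103, 1976.
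\bibitem{Val} A.~Valfells. Minimal piecewise linear cones in $\R^4$. \emph{Math. Scand.}, doi:10.7146/math.scand.a-140336.
\bibitem{Wan} G.~Wang. Generalized Bernstein theorem for stable minimal Plateau surfaces. Preprint, 2022.
\bibitem{Whi86} B.~White. Regularity of the singular sets in immiscible fluid interfaces and solutions to other Plateau-type problems. \emph{Proc. Centre Math. Anal. Austral. Nat. Univ.} 12, 1986.
\bibitem{Whi96} B.~White. Existence of least-energy configurations of immiscible fluids. \emph{J. Geom. Anal.} 6, 1996.
\end{thebibliography}

\end{document}
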